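# Tracy–Widom fluctuations for the inviscid Burgers equation with random kicks

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider the inviscid Burgers equation on the line,
$$\frac{\partial u}{\partial t}+\frac{\partial}{\partial x}\Big(\frac{u^2}{2}\Big)=-\sum_{n\in\mathbb Z}V_n'(x)\,\delta(t-n),\tag{1.1}$$
with independent, spatially homogeneous kicks of Poisson type. Let $\omega$ be a Poisson process on $\mathbb Z\times\mathbb R\times[0,1]$ with intensity $\mu(m)\,dz\,dm$ at each integer time. Here $\mu$ is any measurable function bounded between two positive constants. A point $(n,z,m)$ of $\omega$ is called a *pin* with *mark* $m$. We put $V_n(z)=m$ at a pin, and $V_n(z)=0$ elsewhere.

As in [BCK], the equation is understood through its variational principle. For integers $s<t$ let
$$G(s,x;t,y)=\max_{\gamma_s=x,\ \gamma_t=y}\Big\{\sum_{s<n<t}V_n(\gamma_n)-\frac12\sum_{s\le n<t}(\gamma_{n+1}-\gamma_n)^2\Big\}.\tag{1.2}$$
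The bracket is minus the action. We call it the *value* of $\gamma$, and we call the optimal paths *minimizers*. The solution with initial potential $h_0$ is $u=-\partial_yh$, where $h(t,y)=\sup_x\{h_0(x)+G(0,x;t,y)\}$.

E, Khanin, Mazel and Sinai [EKMS] used minimizers to construct and describe the stationary solution of the forced Burgers equation on the circle. Stationary solutions on the line were obtained in [BCK] for Poisson forcing and in [Ba] for kicks. The central conjecture in this subject is that the large-scale statistics on the line are those of the Kardar–Parisi–Zhang class [KPZ], [BK]. Such limit laws are known for exactly solvable models [BDJ], [J], [MQR], [DOV]. They are also known for models that a vanishing parameter brings close to a solvable one [BM], [KQ], [R]. Equation (1.1) has no small parameter, and no formula is known for its invariant measure. We prove that it nevertheless has the conjectured limit.

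Let $\mathcal A$ be the stationary Airy$_2$ process, and put
$$\mathfrak A^s(y)=(s/2)^{1/3}\mathcal A\big(2^{-1/3}s^{-2/3}y\big)-y^2/2s .$$

**THEOREM 1.1.** *There are a constant $v$ and a slowly varying function $A=A(T)$, bounded between two positive constants, such that as $T\to\infty$*
$$\frac{G(0,0;T,A^{1/3}T^{2/3}y)-vT}{A^{2/3}T^{1/3}}\ \Longrightarrow\ \mathfrak A^1(y)$$
*in the topology of locally uniform convergence. In particular, $G(0,0;T,0)$, centered by its mean and divided by its standard deviation, converges to the standardized GUE Tracy–Widom law.*

**THEOREM 1.2.** *Let $\varphi$ be continuous with at most linear growth, and let $h_0(x)=A^{2/3}T^{1/3}\varphi(A^{-1/3}T^{-2/3}x)$. Then*
$$\frac{h(T,0)-vT}{A^{2/3}T^{1/3}}\ \Longrightarrow\ \sup_x\{\varphi(x)+\mathfrak A^1(x)\}.$$

For a fluid initially at rest, the limit is one half of a GOE Tracy–Widom variable [J].

Let us indicate why the invariant measure should be white noise on large scales. Two minimizers with a common starting point coincide up to some pin, and leave it with different velocities. Integration by parts expresses the correlations of $u$ through a single bounded random variable $\lambda$, essentially the jump of velocity at this pin (Section 2). If $\lambda$ were constant, the resulting identity would be Stein's equation for Brownian motion. It is not constant. However, it is not small (Sections 3 and 4), and its conditional mean given all macroscopic information is asymptotically a constant $A/2$. This loss of memory is the main step, and occupies Section 5.

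In Section 6 we deduce that every scaling limit acts on Brownian profiles exactly as the directed landscape of [DOV] does. In Section 7 we show that this determines the limit, because the Airy process is locally Brownian. Three proofs are postponed to the appendices.

Several of the ideas have predecessors. Gu and Quastel [GQ] used integration by parts and a pair of polymers to prove that white noise is invariant for the KPZ equation. In their setting the analogue of $\lambda$ is constant. Section 5 is a ratio limit theorem in the spirit of Kesten [Ke]. Section 7 follows the principle that a monotone and consistent scheme converges [BS]. It exchanges time slices, as [DZ] does, and it relies on the Brownian Gibbs property [CH], [D].

We do not treat the smooth Gaussian forcing of [EKMS], since our proof uses the exact coalescence of minimizers at pins. We also do not prove that $A(T)$ has a limit.

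## 2. The variational principle and integration by parts

The letters $c,C$ denote positive constants, except that $c$ is also used for a level in Sections 3 and 5 and Appendix A. A *slab* is a time interval together with its kicks. A kick at the junction of two slabs changes values by at most 1. We attach it to one of them and omit it from estimates. We also ignore the rounding of large times to integers. The symbol $\star$ denotes max-convolution, as in $(f\star G)(y)=\sup_x\{f(x)+G(x,y)\}$.

The law of $\omega$ is invariant under translations, reflection, time reversal and the shears $(n,z)\mapsto(n,z+\theta n)$. Shears map minimizers to minimizers. Consequently
$$\hat G(s,x;t,y)=G(s,x;t,y)+\frac{(y-x)^2}{2(t-s)}\in[0,t-s]$$
is stationary in $(x,y)\in\mathbb R^2$. Minimizers between fixed points, or between pins, are almost surely unique. By the usual exchange of paths, minimizers are ordered as their endpoints are.

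Let $\kappa_n=\gamma_{n+1}-2\gamma_n+\gamma_{n-1}$ be the *kink* of a path. Straightening the path at time $n$ saves kinetic energy $\kappa_n^2/4$. Hence a minimizer has $|\kappa_n|\le2$, and $\kappa_n=0$ unless it visits a pin at time $n$. Put
$$\bar\mu(m)=\int_m^1\mu,\qquad \beta(m)=\bar\mu(m)/\mu(m)\asymp1-m .$$

**LEMMA 2.1.** *Let $\gamma,\gamma^1,\dots,\gamma^r$ be the minimizers of problems of the form (1.2), possibly with boundary data independent of $V_n$. Let $G^i$ be the value of $\gamma^i$, and let $f=f(G^1,\dots,G^r)$ be smooth. Provided the terms are integrable,*
$$E[\kappa_nf]=\sum_iE\big[\partial_if\cdot\beta(m)(\kappa_n-\kappa_n^i);\ \gamma\text{ and }\gamma^i\text{ visit the same pin }(n,z,m)\big].\tag{2.1}$$

*Proof.* Let $\Delta(z)$, $\Delta_i(z)$ be the losses caused by forcing the paths through an empty point $(n,z)$. They are locally Lipschitz, and $-\Delta'(z)$ is the kink of the forced path. Adding the pin $(n,z,m)$ raises $G^i$ by $(m-\Delta_i(z))_+$, and $\gamma$ visits it if $m>\Delta(z)$. Extend $\bar\mu$ by zero beyond $1$. The function
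$$\Xi(z)=\int_0^\infty\bar\mu(\Delta(z)+q)\,f\big(G^i+(q+\Delta(z)-\Delta_i(z))_+\big)\,dq$$
is Lipschitz with compact support, so $\int\Xi'=0$. By the Mecke formula, the expectation of this identity is (2.1). □

Let $\gamma\le\gamma'$ be two minimizers issued from $(0,0)$, with values $G,G'$. Let $\tau$ be the last time at which they coincide, and put $d=\gamma'_{\tau+1}-\gamma_{\tau+1}$ and $X=G'-G$. If $\tau\ge1$, they separate at a pin, the *branch point*. With $m$ its mark, define the *impulse*
$$\lambda=\beta(m)\,d .$$
If $\tau=0$, put $\lambda=0$. Since $d\le4$ at a branch point, $0\le\lambda\le C$.

Only the branch point contributes to (2.1). Writing $\kappa(w)=\sum_nw(n)\kappa_n$, we get
$$E[\kappa(w)f(X)]=-E[w(\tau)\lambda f'(X)].\tag{2.2}$$
Moreover, $\partial_y\hat G(0,0;t,y)=-\kappa(w)$ for $w(n)=n/t$. If $f$ depends on the values from $(0,0)$ to finitely many points at times $\le t$, it follows that
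$$E[\partial_y\hat G(0,0;t,y)\,f]=\sum_iE\big[\partial_if\cdot\epsilon_i\,(\tau_i/t)\,\lambda_i\big].\tag{2.3}$$
Here $\tau_i,\lambda_i$ refer to the pair $(\gamma,\gamma^i)$, and $\epsilon_i=\pm1$ according as $\gamma^i$ leaves $\gamma$ to the right or to the left.

*At scale $\ell$* we measure time, space and value in units $\ell$, $\ell^{2/3}$, $\ell^{1/3}$. We also subtract $v$ times the duration, with $v$ as in (c) below. The functions $G,\hat G$ are then written $\mathcal L,\hat{\mathcal L}$. A slab is *$b$-regular* if
$$|\hat{\mathcal L}(s,x;t,y)|\le b+|x|^{1/2}+|y|^{1/2}$$
for all $x,y$ and all $s<t$ in the slab. It is *upper $b$-regular* if the bound holds for $\hat{\mathcal L}$ without the absolute value.

**LEMMA 2.2.**

(a) *The oscillation of $\hat G(0,\cdot\,;t,\cdot)$ on a square of side $a$ exceeds $u$ with probability at most $Ce^{-cu^2/a}$.*

(b) *The minimizer from $(0,0)$ to $(t,0)$ satisfies $P(|\gamma_s|>x)\le Ce^{-cx^3/r^2}$, where $r=\min(s,t-s)$. Also $P(\max|\gamma|>x)\le Ce^{-cx^3/t^2}$.*

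(c) *There is $v$ such that $P(|\hat G(0,0;t,0)-vt|>ut^{1/3})\le Ce^{-cu^{3/2}}$.*

(d) *At any scale, a slab of duration $\varepsilon\le1$ fails to be $b$-regular, $b\ge1$, with probability at most $C\exp(-cb^{3/2}\varepsilon^{-1/2})$. The same holds with the exponent $1/4$ in place of $1/2$.*

*Proof.* (a) Let $Y$ be an increment of $\hat G$ over a distance $a$ in $y$. By (2.3), $E[Ye^{rY}]\le Cra\,Ee^{rY}$ for $r>0$. Hence $Ee^{rY}\le e^{Cr^2a}$. Time reversal gives the same bound in $x$, and chaining gives (a).

(b) Put $Y(z)=\hat G(0,0;s,z)+\hat G(s,z;t,0)$. If $|\gamma_s|>x$, then $Y(z)-Y(0)\ge z^2/2r-1$ for some $|z|>x$. Apply (a) on dyadic shells.

For the maximum, bisect the time interval repeatedly, and use the barrier $x(1-2^{-j/4})$ at level $j$. By ordering, a first violation at level $j$ is no more likely than a deviation $cx2^{-j/4}$ of a minimizer with both endpoints on the previous barrier. This gives the bound $\sum_jC2^j\exp(-cx^32^{5j/4}/t^2)$.

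(c) The mean $M(t)$ is superadditive, and $M(2t)\le2M(t)+Ct^{1/3}$ by (a). Hence $|M(t)-vt|\le Ct^{1/3}$ for some $v$. Let $a=\sqrt u\,t^{2/3}$, and compare $\hat G(0,0;t,0)$ with $\hat G(0,3a;t,3a)$. Outside probability $Ce^{-cu^{3/2}}$, they differ by at most $ut^{1/3}$, by (a). Outside the same probability, they equal two independent, identically distributed values of paths confined to disjoint strips, by (b). Symmetrization gives (c).

(d) We use the following composition rule. Suppose that consecutive slabs of total duration at most 1 satisfy $|\hat{\mathcal L}|\le\epsilon_i(b_i+|x|^{1/4}+|y|^{1/4})$, with $\sum\epsilon_i$ bounded. Then their union satisfies
$$|\hat{\mathcal L}|\le\sum\epsilon_ib_i+C\sum\epsilon_i\,(1+|x|^{1/4}+|y|^{1/4}).\tag{2.4}$$
The lower bound comes from the chord. The upper bound holds because a deviation $r$ from the chord costs at least $cr^2$.

By (a), (c) and a union bound, outside the stated probability all dyadic subintervals of relative length $2^{-j}$ satisfy the hypothesis with $b_i=b$ and $\epsilon_i=c_12^{-j/6}$, where $c_1$ is small. Any interval is a union of such intervals, at most two of each length. □

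As $\ell\to\infty$, the functions $\mathcal L_{s,t}=\mathcal L(s,\cdot\,;t,\cdot)$, for dyadic rationals $s<t$, are therefore tight in $C(\mathbb R^2)$. Write $\mathcal L_t=\mathcal L_{0,t}$. Every limit point has the following properties.

**(L1)** $\mathcal L_{r,t}=\mathcal L_{r,s}\star\mathcal L_{s,t}$. Disjoint time intervals are independent, and the law is homogeneous in time.

**(L2)** $\hat{\mathcal L}_t$ is stationary on $\mathbb R^2$.

**(L3)** The supremum of $|\hat{\mathcal L}_t|$ on a square of side $t^{2/3}$ exceeds $ut^{1/3}$ with probability at most $Ce^{-cu^{3/2}}$. The bound (a) holds for $a\le t^{2/3}$.

**(L4)** For $t,r>0$ there are random functions $\mathcal L^j$, $j\in\mathbb Z$, such that subfamilies with index sets at mutual distance $\ge8$ are independent. Outside probability $Ce^{-cr^3/t^2}$, we have $\mathcal L^j=\mathcal L_t$ on $[jr,(j+1)r]\times[(j-1)r,(j+2)r]$.

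To obtain (L4), resample the pins outside $[(j-3)r,(j+4)r]$, independently for each $j$. Then use (b) and ordering, and pass to the limit jointly.

## 3. Shocks and the size of the impulse

Fix the source $(0,0)$ and two terminal data at time $t$. These are upper semicontinuous functions, equal to $-\infty$ outside compact intervals $J<J'$ respectively. Let $\phi_n(z)=G(0,0;n,z)$. Let $\psi_n(z)$, $\psi'_n(z)$ be the best values from $(n,z)$ for the two terminal data.

The difference $D_n=\psi_n'-\psi_n$ is continuous, nondecreasing and onto. Its derivative is the difference of the two outgoing velocities. For all but countably many *levels* $c$, there is a unique $\sigma_n$ with $D_n(\sigma_n)=c$. This is the position of the shock between the two terminal data when the first is raised by $c$. Define
$$H=\max(G+c,G'),\qquad\Delta_n(c)=H-\phi_n(\sigma_n)-\psi_n'(\sigma_n),$$
$$N(k)=\int dc\sum_{0<n<t}P(\Delta_n(c)\le k).$$
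Thus $N(k)$ measures the time during which a nearly optimal path can touch the shock.

**LEMMA 3.1.** *For $k\ge1$ we have $N(k)\le Ck^C$, uniformly in $t$ and in the data.*

The proof is given in Appendix A. We also need an elementary inequality. Suppose that a path through $(n-l,x)$, $(n,\sigma_n)$, $(n+1,u)$ has value at least $H-k$. Replacing this portion by a straight segment loses at most $l$ in marks, and cannot produce a value above $H$. Hence
$$\big|(\sigma_n-x)/l-(u-\sigma_n)\big|\le2\sqrt{k+l}.\tag{3.1}$$

**PROPOSITION 3.2.** *Suppose that $J,J'\subset[-t,t]$ are at distance at least $\sqrt t$. Then for $0<\eta<1$,*
$$P(d\le\eta)+P(\tau\ge1,\ \lambda\le c\eta^3)\le C\eta+o(1),\qquad t\to\infty .$$

*Proof.* First apply the Mecke formula at the branch point, and change variables by $c=D_n(z)$. This gives
$$P(\tau\ge1,\ m\ge1-\eta^2,\ d>\eta)\le C\eta^2\cdot\eta^{-1}N(1).$$
It remains to bound $P(d\le\eta)$. Let $n=\tau+i$ be the first time after $\tau$ at which one of the minimizers visits a pin, or $n=t$ if there is none. Then $\gamma'_n-\gamma_n=id$.

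A straight segment is a minimizer only if, at each interior time, there is no pin of mark $\ge1/2$ within distance $1/2$. If $n=t$, the minimizers contain a straight segment of duration $\sqrt t$, with position and slope $O(t)$. This has probability $o(1)$.

Otherwise suppose, by symmetry, that $\gamma$ visits the pin $(n,z,m)$. Apply the Mecke formula to this pin, and replace the variable $m$ by $c=X$. The Jacobian is 1. We have $z\le\sigma_n\le\gamma_n'\le z+i\eta$, so $z$ ranges over an interval of length $i\eta$.

After the pin is removed, $\gamma'$ is unchanged and $H=G'$. Moving $\gamma_n'$ to $\sigma_n$ shows that $\Delta_n(c)\le4i^2$. Furthermore, the last $i$ steps of $\gamma'$ form a straight minimizer ending within distance $i$ of $\sigma_n$. By (3.1), its slope lies in an interval of length $Ci$ determined by the kicks after time $n$.

Condition on the kicks outside $(n-i,n)$. Such a segment then exists with probability at most $Ci^Ce^{-ci}$. The kicks in $(n-i,n)$ change $\Delta_n$ by at most $2i$. The total contribution is therefore at most
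$$\sum_iC\,i\eta\cdot i^Ce^{-ci}N(4i^2+2i)\le C\eta .\qquad\square$$

## 4. Coalescence and peaks

**LEMMA 4.1.** *Consider the minimizers from $(0,0)$ to $(t,\pm Rt^{2/3})$, and take $\limsup$ as $t\to\infty$.*

(a) *For fixed $R$, $P(\tau\le\varepsilon t)\to0$ as $\varepsilon\to0$.*

(b) *For fixed $\varepsilon$, $P(\tau\le(1-\varepsilon)t)\to0$ as $R\to0$.*

*Proof.* (a) By shear invariance, $E(\gamma_1'-\gamma_1)=2Rt^{-1/3}$. So $P(\tau=0)\to0$ by Proposition 3.2.

For $s\le t/8$, let $w$ be the tent function of height 1 on $[0,4s]$. The variable $D_{4s}(0)$ does not depend on the kicks in the support of $w$. Hence (2.2) gives
$$E[\lambda;\ s\le\tau<2s]\le2E\big|\kappa(w)(X-D_{4s}(0))\big|.$$
Let $Y$ be the largest of $|\gamma_{2s}|,|\gamma_{4s}|,|\gamma'_{4s}|$. Then $|\kappa(w)|\le CY/s$. Also $|X-D_{4s}(0)|\le D_{4s}(Y)-D_{4s}(-Y)$, since $X$ lies between $D_{4s}(\gamma_{4s})$ and $D_{4s}(\gamma'_{4s})$.

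By stationarity of $\hat G$, we have $E[D_{4s}(r)-D_{4s}(-r)]\le Crt^{-1/3}$. Take $r=s^{2/3}(t/s)^{1/12}$. The event $Y\le r$ contributes at most $C(s/t)^{1/6}$. So does the event $Y>r$, by Lemma 2.2(a),(b) and Hölder's inequality. Summing over dyadic $s$ gives $E[\lambda;\tau\le\varepsilon t]\le C\varepsilon^{1/6}$. Now use Proposition 3.2.

(b) With the tent function on $[0,t]$, (2.2) and Lemma 2.2 give
$$E[w(\tau)\lambda]\le\|\kappa(w)\|_2\,\|X-EX\|_2\le C\sqrt R .$$
By Proposition 3.2, $\tau$ lies near $0$ or near $t$ with high probability. The first possibility is excluded by (a) and ordering. □

Shear invariance, time reversal and ordering give the following consequences at any large scale, for a slab of duration of order one. As $\delta\to0$, with probability tending to one:

**(C1)** All minimizers from a fixed point to a fixed interval of length $2\delta$ coincide, except near the final time.

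**(C2)** For fixed $R$, all minimizers from $[-\delta,\delta]$ to $[-R,R]$ have a common point.

For (C2), note that the minimizers from $0$ to $\pm R$ share an initial segment. The minimizers from $\pm\delta$ to $\pm R$ join them within this segment.

The next lemma, proved in Appendix B, produces thin slabs that force minimizers through prescribed places. Let $Q_\pm$ be the squares of radius $\delta$ around $(\pm1,\pm1)$.

**LEMMA 4.2.** *There is $C_1$ with the following property. For $B\ge1$ and $\delta,\alpha\in(0,1/8)$, there are an arbitrarily small $\varepsilon$ and a $p>0$ such that the following holds at all large scales. For a slab of duration $\varepsilon$, there are a number $B'\in[B,C_1B]$ and an event $\mathcal P$, determined by the pins in $[-2,2]$, with $P(\mathcal P)\ge p$ and:*

(i) *On $\mathcal P$, each $Q_\pm$ contains the endpoints of a path in $[-2,2]$ of value at least $B'$.*

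(ii) *Given $\mathcal P$, the following decreasing event $\mathcal U$ has probability at least $1-\alpha$: the slab is upper $C_1B$-regular, $\mathcal L_\varepsilon\le B'+1$ on $Q_\pm$, and elsewhere*
$$\mathcal L_\varepsilon(x,y)\le1+|x|^{1/2}+|y|^{1/2}-(x-y)^2 .$$

*The same holds with a single square around $(0,0)$.*

## 5. Loss of memory at the branch point

Fix $R$. A problem as in Section 3 is *admissible at scale $T$* if $t\in[T/R,RT]$, and $J,J'\subset[-RT^{2/3},RT^{2/3}]$ are at distance at least $T^{2/3}/R$. The data may be random, provided they are independent of the kicks before $t$. By Lemmas 4.1(a) and 2.2(b) and ordering, $\tau/t$ stays away from $0$ and $1$ in probability. Define $A(T)=2E\lambda$ for the endpoints $(T,\pm T^{2/3})$. By Proposition 3.2, $A(T)$ is bounded between two positive constants for large $T$.

Fix a small $\varepsilon_0>0$ and then a large integer $\rho$. Let $I_k$ be the interval containing $\tau$ in the partition of time into intervals of length $\rho^{-k}T$. Let $I_k^+$ be a concentric enlargement, of length $\ell_k$. At scale $\ell_k$ we arrange that $I_k^+=[0,1]$ and $I_k=[\varepsilon_0,1-\varepsilon_0]$. The intervals $I_k^+$ are nested. Put
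$$\mathcal G_k=\sigma\big(I_k,\ X,\ \text{the data and the kicks outside }I_k^+\big),\qquad\Lambda_k=E[\lambda\mid\mathcal G_k].$$
A uniformly bounded family $\Phi=\Phi_T$ is called *macroscopic* if
$$\lim_{k\to\infty}\limsup_{T\to\infty}E\big|\Phi-E[\Phi\mid\mathcal G_k]\big|=0 .$$
Bounded, uniformly continuous functions of $\tau/T$ and of $\mathcal L$ at scale $T$ are macroscopic. Indeed, by Lemma 2.2(d), with high probability all candidate slabs $I_k^+$ simultaneously satisfy
$$|\hat{\mathcal L}|\le\rho^{-k/12}(1+|x|^{1/4}+|y|^{1/4}).$$
Replacing $I_k^+$ by the bare parabola therefore changes $\mathcal L$ very little.

**THEOREM 5.1.** *For admissible problems and macroscopic $\Phi$,*
$$E\big[(\lambda-A(T)/2)\,\Phi\big]\to0\qquad\text{as }T\to\infty .$$

In particular, $A$ is slowly varying.

We work at scale $\ell_k$. Let $\phi$ be the profile at the bottom of $I_k^+$, and let $\psi,\psi'$ be the profiles at the top. Let $\sigma$ be the first point where $\psi'-\psi=X$. We place the spatial origin at the point of the grid $\ell_k^{2/3}\mathbb Z$ nearest to $\sigma$. This choice is $\mathcal G_k$-measurable. Let $\mathcal H_k$ be the event that both of the following hold.

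**(H1)** $-M(1+x^2)\le f(x)-f(0)\le M(1+|x|)$ for $f=\phi,\psi,\psi'$ and all $x$.

**(H2)** The slab $I_k^+$ is $M$-regular, and both minimizers enter and leave it in $[-M,M]$.

**LEMMA 5.2.** *For each $\alpha>0$ there is $M$ such that, for all large $K$ and then all large $T$, the average of $P(\mathcal H_k^c)$ over $K<k\le2K$ is at most $\alpha$.*

*Proof.* Outside probability $\alpha/4$, the branch point lies in a fixed compact set at scale $T$, and $I^+_{K_0}$ is well inside $(0,t)$ for a fixed $K_0$. Let $z_k$ be the grid point at scale $\ell_k$ nearest to the branch point. There are at most $C\rho^{CK}$ possible sequences $(I_k,z_k)$, $K_0\le k\le2K$.

For a fixed sequence and $k<2K$, let $b_k\ge1$ be the regularity constant of the two slabs forming $I_k^+\setminus I_{k+1}^+$. We take it at scale $\ell_k$, centered at $z_k$, with exponent $1/4$. Let $b_{2K}$ be the constant of the whole slab $I_{2K}^+$. These variables are independent, and $Ee^{b_k}\le C$. A union bound shows that, with probability tending to one as $K\to\infty$, we have $\sum b_k\le CK$ for every sequence, and so for the actual one.

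Let $M_k\ge1$ be the best constant in the upper bound of (H1), centered at $z_k$. Suppose that $f(x)-f(0)\le M(1+|x|)$, and that $g=f\star\mathcal L$ for a $b$-regular slab of duration between $\varepsilon_0/2$ and $1$. The maximizer for $g(y)$ is $O(M+b+|y|)$. Using it as a trial point for $g(y')$, we get
$$|g(y)-g(y')|\le C(M+b+|y|+|y'|)|y-y'|+C\big(b+\sqrt{M+|y|+|y'|}\big).$$
For $|y'|\le1$ and $|y|\ge M+b$, the hypothesis gives directly $g(y)-g(y')\le C(M+b)|y|$.

Passing to the next scale multiplies slopes by $\rho^{-1/3}$ and additive constants by $\rho^{1/3}$. For $\rho$ large, therefore,
$$M_{k+1}\le C\rho^{-1/3}(M_k+b_k)+C\rho^{1/3}\big(b_k+\sqrt{M_k}\big)\le\tfrac12M_k+C_\rho b_k .$$
The lower bound in (H1) holds at scale $k+1$ with constant $C_\rho(M_k+b_k)$.

By (2.4), the whole slab $I_k^+$ is $b_k^*$-regular, with $b_k^*=C\sum_{j\ge k}2^{k-j}b_j$. The minimizers pass through the branch point. Hence they enter and leave $I_k^+$ within distance $C(M_k+b_k^*)$ of $z_k$, and $\sigma$ lies between them.

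The variable $M_{K_0}$ is tight. So $\sum_{K<k\le2K}(M_{k-1}+b_{k-1}+b_k^*)\le CK$ with high probability. Markov's inequality and a bounded change of origin finish the proof. □

Until the proof of Theorem 5.1, we fix the slab, the kicks outside it, and a choice of origin satisfying (H1). We consider only levels $c$ that produce this origin. Subtract the constants $\phi(0)$, $\psi(0)$, $\psi'(0)$ from the profiles, shifting $X$ accordingly, and put $\bar\psi=\max(\psi,\psi')$.

Distant paths may compete with the two minimizers, and we have to keep track of them. Let $W\gg M$. Let $\Gamma$ be the best value, for the data $(\phi,\bar\psi)$, of a path that starts outside $[-W,W]$. Let $\Gamma'$ be the same for paths that in addition avoid $[-W/2,W/2]$. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$q=E\chi(\Gamma'-W^{6/5}).$$
This number may be very small. It will cancel between the next two lemmas. We call $[-W/4,W/4]$ the *core*.

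**LEMMA 5.3.** *For $W$ large and every Borel set $\mathcal S$ of levels,*
$$E[\lambda;\ \tau\in I_k,\ \mathcal H_k,\ X\in\mathcal S]\le C(W)\,q\,|\mathcal S| .$$

*Proof.* On $\mathcal H_k$ we have $\Gamma'\le CM^2\le W^{6/5}$. Condition on the pins outside $[-W/2,W/2]$, which determine $\Gamma'$. It suffices to prove the conditional bound without the factor $q$.

Restrict the entry and exit points to $[-M,M]$. This changes nothing on $\mathcal H_k$. Let $G$ be the value of the left minimizer, and let $G_{\rm out}$ be the best value of a competing path that leaves the core. Put $g=1-\chi(G-G_{\rm out}-1)$. By (H2), $g=1$ on $\mathcal H_k$.

If the minimizer comes within one microscopic unit of the boundary of the core, then $g=0$. So the proof of Lemma 2.1 applies, under our conditioning, to $f(X)g$, where $f'$ approximates $1_{\mathcal S}$ and $|f|\le|\mathcal S|$.

Take for $w$ the tent function on $I_k^+$. When $g>0$ we have $|\kappa(w)|\le CW\ell_k^{-1/3}$. The terms containing $f'$ all have the same sign. Their sum is at least $c\,\ell_k^{-1/3}$ times the quantity to be bounded.

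The path realizing $G_{\rm out}$ consists of two minimizers. Each meets $\gamma$ in a single stretch, so there are at most four common pins at which the kinks differ. The terms containing the derivative of $g$ are thus at most $C\ell_k^{-1/3}|\mathcal S|$. □

**LEMMA 5.4.** *Fix $M$ and a small $\alpha$. For $W$ large, there are constants $p_0,\theta_0>0$ independent of $k$, numbers $a_k$ independent of the problem, and macroscopic variables $0\le\Psi_k\le2\theta_0$, such that for large $T$*
$$E[\Psi_k;\ \tau\in I_k,\ X\in dc]\ge p_0\,q\,dc ,$$
$$\big|E[\Psi_k(\lambda-a_k);\ \tau\in I_k,\ X\in dc]\big|\le C\alpha\,E[\Psi_k;\ \tau\in I_k,\ X\in dc].$$

*Proof.* We force the minimizers through three peaks, and adjust $X$ by a shear.

*Construction.* Divide $I_k^+$ into a bottom layer $[0,\varepsilon]$, an inner slab, and a top layer $[1-\varepsilon,1]$. Let $\tau_0,\lambda_0$ refer to the minimizers from $(\varepsilon,0)$ to $(1-\varepsilon,\pm1)$. The constant $\varepsilon_0$ is fixed so small that $P(\tau_0\in I_k)\ge1/2$. Put
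$$a_k=E[\lambda_0\mid\tau_0\in I_k].$$

Let $b^+$ be the upper regularity constant of the inner slab. Let $b^-$ be minus the infimum of its $\hat{\mathcal L}$ on $[-2,2]^2$. Choose $b_0$ so that $P(b^\pm>b_0)\le\alpha$. When $b^\pm\le b_0+1$, inner minimizers with endpoints in $[-2,2]$ stay in an interval $[-R_0,R_0]$.

Let $\mathcal C$ be the event that, in the slab $[\varepsilon,\varepsilon_0/2]$, all optimal paths from $[-\delta,\delta]$ to $[-R_0,R_0]$ confined to the core have a common point. By (C1) and (C2), we can choose $\delta\le\alpha$ so that two things hold with probability $1-C\alpha$ when $W$ is large. First, $\mathcal C$ occurs. Second, moving the endpoints $\pm1$ by at most $\delta$ changes neither the event $\tau_0\in I_k$ nor, on this event, $\lambda_0$.

Put $\theta_0=C(M+b_0)$. Take $W$ much larger than all these constants, and $B=W^{3/2}$. Apply Lemma 4.2 with one peak in the bottom layer and two in the top layer. Denote the combined events by $\mathcal P$ and $\mathcal U$, and put
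$$\chi_0=1_{\mathcal P\cap\mathcal C\cap\mathcal U}\ \chi(b^+-b_0)\,\chi(b^--b_0).$$

Let $S_\theta$ translate the bottom layer by $\theta$, leave the top layer fixed, and shear the inner slab linearly in between. It preserves the law of the kicks. Define
$$\Psi_k(\omega)=\chi(\Gamma-W^{6/5})\int_{-\theta_0}^{\theta_0}\chi_0(S_{-\theta}\omega)\,d\theta .$$
Put $\Psi_k=0$ if (H1) fails. The events $\mathcal P,\mathcal C,\mathcal U$ involve only kicks outside $I_{k'}^+$ for large $k'$. The remaining factors are continuous functions of $\mathcal L$, determined with high probability by a compact set. Hence $\Psi_k$ is macroscopic.

*The minimizers in $S_\theta\omega$.* Suppose that $\chi_0(\omega)>0$ and $|\theta|\le\theta_0$. Call a path a *peak path* if it uses the bottom square and one of $Q_\pm$. Let $B'$, $B''$ be the heights of the bottom and top peaks. The following bounds follow from (H1) and the definition of $\chi_0$.

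- The best peak paths have value $B'+B''+O(1)$, with a constant independent of $W$. They stay in the core, since leaving it costs $cW^2\gg B$.
- Any other path starting in $[-W,W]$ has value at most $\max(B',B'')+CMW$.
- A path that starts outside $[-W,W]$ and enters $[-W/2,W/2]$ has negative value.

We may therefore replace $\Gamma$ by $\Gamma'$ in $\Psi_k$. Whenever $\chi(\Gamma'-W^{6/5})>0$, both minimizers are peak paths.

Let $X_0(\theta)$ be the value of $X$ computed with peak paths only. It is a function of the pins $\omega_{\rm c}$ of $\omega$ in the core. Take a level $c$ at which $\psi'-\psi$ has a unique crossing. This crossing lies between the two top peaks. Thus $X_0(\theta)=c$ exactly when the best value for $\psi'$ through the right peak exceeds by $c$ the best value for $\psi$ through the left peak.

On $\mathcal C$, the parts of these two values below the common point cancel. In the unsheared coordinates, $S_\theta$ adds $\theta y/(1-2\varepsilon)$ to a path that leaves the inner slab at $y$, up to terms common to both. So the difference of the two values has derivative $2+O(\alpha)$ in $\theta$. At $\theta=0$ it differs from $c$ by at most $C(M+b_0)$, because the top peaks have equal heights to within 1.

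Hence $X_0(\theta)=c$ has exactly one root $\theta^*=\theta^*(c,\omega_{\rm c})$ in $[-\theta_0,\theta_0]$. Shears preserve impulses. At this root, the branching time and the impulse are therefore those of the minimizers from $(\varepsilon,0)$ to two points within $\delta$ of $\pm1$.

*The density.* Let $g=1$ or $g=\lambda$. Change variables first by $S_\theta$, and then from $\theta$ to $c$. We obtain
$$\frac{E[\Psi_kg;\ \tau\in I_k,\ X\in dc]}{dc}=E\left[\chi_0\cdot\chi\big(\Gamma'(S_{\theta^*}\omega)-W^{6/5}\big)\,\frac{g\,1_{\tau\in I_k}}{X_0'(\theta^*)}\right].$$
The last factor is a function of $\omega_{\rm c}$. Given $\omega_{\rm c}$, the variable $\Gamma'(S_{\theta^*}\omega)$ has its unconditional law, because $\theta_0\le W/4$. So the conditional expectation of the first two factors is at most $q1_{\mathcal P}$.

For the lower bound, replace $b^-$ by its version for paths confined to the core, which is larger. The event $\mathcal U\cap\{b^+\le b_0\}$ and the factor containing $\Gamma'$ are both decreasing in the pins outside the core. By the Harris inequality, the conditional expectation is at least
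$$q\,1_{\mathcal P\cap\mathcal C\cap\{b^-\le b_0\}}\,P(\mathcal U,\ b^+\le b_0\mid\omega_{\rm c}).$$
This has mean at least $(1-C\alpha)qP(\mathcal P)$.

Finally, $\mathcal P$ is independent of the inner slab. The density therefore equals
$$\tfrac12\,qP(\mathcal P)\big(E[g_0;\ \tau_0\in I_k]+O(\alpha)\big),$$
where $g_0=1$ or $g_0=\lambda_0$ respectively. Both assertions follow. □

*Proof of Theorem 5.1.* Pass to a subsequence along which $E\Lambda_k^2\to e_k$ for every $k$. The sequence $e_k$ increases to a finite limit $e_\infty$. For macroscopic $\Phi$ with $|\Phi|\le1$, approximation by $\mathcal G_{k'}$-measurable variables gives
$$\limsup_T\big|E[(\lambda-\Lambda_k)\Phi]\big|\le\sqrt{e_\infty-e_k}.\tag{5.1}$$

Fix $\alpha$. Choose $\eta$ with $P(\lambda<\eta)\le\alpha$, then $M$ by Lemma 5.2, and then the constants of Lemma 5.4. For large $K$, there is $k\in(K,2K]$ with $P(\mathcal H_k^c)\le2\alpha$ both for the given problem and for the one defining $A(T)$. The $\mathcal G_k$-measurable event
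$$\mathcal E=\big\{E[\lambda1_{\mathcal H_k}\mid\mathcal G_k]\ge\eta/2\big\}$$
then has probability at least $1-C\alpha$.

By Lemma 5.3, on $\mathcal E$ the conditional law of $X$ on $\{\tau\in I_k\}$ has density at most $2C(W)q/\eta$. Lemma 5.4 now shows that, on $\mathcal E$,
$$E[\Psi_k\mid\mathcal G_k]\ge c_1,\qquad\big|E[\Psi_k(\lambda-a_k)\mid\mathcal G_k]\big|\le C\alpha\,E[\Psi_k\mid\mathcal G_k].$$
The constant $c_1>0$ does not depend on $k$.

Apply (5.1) to $\Psi_k1_{\mathcal E}\,\mathrm{sgn}(\Lambda_k-a_k)$. For large $T$ we get
$$E|\Lambda_k-a_k|\le C\alpha+2\theta_0c_1^{-1}\sqrt{e_\infty-e_K}.$$
For large $K$, the right side is at most $C\alpha$. The same bound holds, with the same $a_k$, for the problem defining $A(T)$. Hence $|a_k-A(T)/2|\le C\alpha$. One more application of (5.1) finishes the proof. □

## 6. Scaling limits and Brownian motion

Let $\mathcal L$ be a limit at scale $T$, along a sequence for which $A(T)\to A$. Rescale space by $A^{1/3}$ and values by $A^{2/3}$. This preserves (L1)–(L4) and makes $A=1$.

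Let $B$ be a standard two-sided Brownian motion. For $z=(z_1,z_2)$, put $n=z_1+z_2$ and
$$\phi_z(x)=B(x)-z_1x_--z_2x_+ .$$

**PROPOSITION 6.1.** *For $z_1,z_2>0$ and $h=\phi_z\star\mathcal L_t$, and for every measurable $F\ge0$,*
$$E\big[e^{nh(0)}F(h-h(0))\big]=e^{t(z_1^3+z_2^3)/6}\,EF(\phi_z).\tag{L5}$$

*Proof.* Place the source at time $-S$, and apply (2.3) to a smooth function $f$ of differences of values, with compact support. Theorem 5.1 replaces each $\lambda_i$ by $1/2$. By Lemma 4.1(b), the factors $\tau_i/t$ tend to 1 as $S\to\infty$.

Let $h_0$ be a limit point of the profile at time $0$, normalized by $h_0(0)=0$. Take all endpoints at time $0$, and integrate (2.3) in $y$. This gives
$$E[(h_0(b)-h_0(a))f]=\frac12\sum_i\int_a^b\mathrm{sgn}(y_i-y)\,dy\ E\partial_if .$$
This is Stein's equation for Brownian motion, so $h_0=B$ in law.

Now let $h_t=h_0\star\mathcal L_t$, and let $f$ depend on the $h_t(y_i)$ and on $h_0(\pm L)$. The minimizer to $(t,y)$ may be restricted to $[-L+1,L-1]$ at time $0$. Together with the endpoint $(0,\pm L)$, it then forms an admissible problem. In the same way as before,
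$$E[(h_t(b)-h_t(a))f]=\frac12\int_a^bE\Big[\sum_i\mathrm{sgn}(y_i-y)\partial_if+\partial_+f-\partial_-f\Big]dy+\text{error}.$$
The error is at most a constant times the expectation of $|\partial_+f|+|\partial_-f|$ on the event that a minimizer to $[a,b]$ is outside $(-L+1,L-1)$ at time $0$.

By (L3), we may take
$$f=\exp\Big\{\sum n_ih_t(y_i)-z_1h_0(-L)-z_2h_0(L)-\tfrac L2(z_1^2+z_2^2)\Big\},\qquad\sum n_i=n .$$
By Girsanov's theorem, the last three terms turn $h_0$ into $\phi_z$ on $[-L,L]$. Let $L\to\infty$, so that the error disappears. We obtain the derivatives of $E\exp\sum n_ih(y_i)$ along the hyperplane $\sum n_i=n$. With $\theta=(z_1-z_2)/2$, integration gives
$$E\exp\sum n_ih(y_i)=c_z\exp\Big\{\theta\sum n_iy_i-\frac14\sum_{i,j}n_in_j|y_i-y_j|\Big\}.\tag{6.1}$$
The exponential on the right equals $E\exp\sum n_i\phi_z(y_i)$. This proves (L5) with some constant $c_z=c_z(t)$.

It remains to compute $c_z$. By (L2), adding the slope $\theta$ to the initial data turns $h(y)$ into $h(y+\theta t)+\theta y+\theta^2t/2$ in law. Hence $c_z=c(n)e^{tn\theta^2/2}$.

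Next apply (6.1) to $z_1h(-y)+z_2h(y)$. By Girsanov's theorem,
$$c_z=E\exp\{z_1(h-\phi)(-y)+z_2(h-\phi)(y)\},$$
where now the initial profile $\phi$ has drifts $z_1,0,-z_2$ on the three intervals determined by $\pm y$. Let $y\to\infty$. By (L3) and (L4), $c_z$ is the product of a function of $z_1$ and a function of $z_2$.

We have $(z_1^3+z_2^3)/6=n^3/24+n\theta^2/2$. So the continuous function $\log c(n)-tn^3/24$ of $z_1+z_2$ is a sum of functions of $z_1$ and $z_2$. It is therefore affine. It vanishes at $n=0$, so it equals $w(t)n$.

By (L1), $w$ is additive in $t$. Taking $n=t^{-1/3}$ in (L3) gives $|w(t)|\le Ct^{1/3}$. Hence $w=0$. □

Let $\mathcal D$ be the directed landscape, normalized so that $\mathcal D_s(0,\cdot)$ has the law of $\mathfrak A^s$. It also satisfies (L1)–(L5); see Appendix C.

## 7. Identification of the limit

We now use only (L1)–(L5). Let $\varepsilon$ be a small dyadic time, and put
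$$\delta=\varepsilon^{0.6},\qquad\eta=\varepsilon^{0.28}.$$
Let $L$ be a multiple of $\delta$ close to $\log(1/\varepsilon)$. A quantity is *negligible* if it is $O(\exp(-\varepsilon^{-c}))$. A *barrier* is a lower semicontinuous function $g\ge-L$ that equals $+\infty$ outside $[-L,L]$.

**PROPOSITION 7.1.** *Fix $s_0>0$. Uniformly in $s\in[s_0,1]$ and in barriers $g$,*
$$\big|P(\mathfrak A^s\star\mathcal L_\varepsilon\le g)-P(\mathfrak A^s\star\mathcal D_\varepsilon\le g)\big|\le C\varepsilon^{1.1}.$$

The process $\mathfrak A^s$ is the top line of the rescaled parabolic Airy line ensemble. We use the following result [D, Theorem 1.8]. Fix $k$ and an interval of length $l\ge1$. The ensemble can be obtained from another one by conditioning on non-intersection, an event of probability at least $e^{-C_kl^3}$. In this other ensemble, given everything else, the top $k$ lines on the interval are independent Brownian bridges. By stationarity, the position of the interval is immaterial.

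We first localize. Apply (L4) with $r=\delta/10$, and for $x\in[jr,(j+1)r)$ put
$$g^\circ(x)=\inf_{|y-x|\le r}\big\{g(y)-\min(\eta,\mathcal L^j(x,y))\big\}.$$
Then $g^\circ(x)\ge\inf_{|y-x|\le r}g(y)-\eta$. The restrictions of $g^\circ$ to sets at mutual distance $\ge\delta$ are independent.

Let $\phi$ be a Brownian motion with bounded drifts, and let $r'\ge r$. By (L3) and a union bound,
$$P\big(\text{a maximizer for }(\phi\star\mathcal L_\varepsilon)(y),\ |y|\le4L,\text{ is at distance}\ge r'\text{ from }y\big)\le\varepsilon^{-C}e^{-cr'^3/\varepsilon^2}.\tag{7.1}$$
For $r'=r$ this probability is negligible, also when $\phi=\mathfrak A^s$. Outside a negligible event we also have $|\hat{\mathcal L}_\varepsilon|\le\eta$ on $[-5L,5L]^2$. So $\{\mathfrak A^s\star\mathcal L_\varepsilon\le g\}$ and $\{\mathfrak A^s\le g^\circ\}$ differ by a negligible event. The same construction applies to $\mathcal D$.

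For a Brownian motion with $B(a)=u$, let $T_{a,b}(u,u')$ be the density of $B(b)$ at $u'$ on the event that $B\le g^\circ$ on $[a,b]$. The randomness of $g^\circ$ is averaged.

**LEMMA 7.2.** *Let $[a,b]\subset[-2L,2L]$, and suppose that $g=+\infty$ outside $[a+3\delta,b-3\delta]$. Then the kernels $T_{a,b}(u,u')$ for $\mathcal L$ and $\mathcal D$ differ by at most $e^{u+u'}$ times a negligible quantity.*

*Proof.* Translate so that $a<0<b$. For complex $z_i$ with real parts in $[1/2,2]$, put
$$\mathcal K_{a,b}(f)=E\exp\Big\{n\sup_{[a,b]}(B-f)-z_1B(a)-z_2B(b)-\tfrac12z_1^2|a|-\tfrac12z_2^2b\Big\}.$$
Let $\Theta$ be the heat kernel minus $T_{a,b}$. Integrating over the height of the path gives
$$\hat\Theta(z):=\iint e^{-z_1u-z_2u'}\Theta(u,u')\,du\,du'=n^{-1}e^{(z_1^2|a|+z_2^2b)/2}\,\mathcal K_{a,b}(g^\circ).$$

Let $g^*(x)=\inf_y\{g(y)-\mathcal L_\varepsilon(x,y)\}$, and put $\mathcal K^j=\mathcal K_{a-j\delta,\,b+j\delta}(g^*)$. Write $\zeta=\operatorname{Im}z$. The exponential moments of the suprema are at most $e^{CL}$. By (7.1) and the Cauchy–Schwarz inequality, replacing $\mathcal K_{a,b}(g^\circ)$ by $\mathcal K^0$ changes $\hat\Theta$ negligibly. In the same way,
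$$\big|e^{(z_1^2|a|+z_2^2b)/2}(\mathcal K^{j}-\mathcal K^{j-1})\big|\le\exp\{CL+j\delta|\zeta|^2-cj^3\varepsilon^{-1/5}\}.$$

Thus $\mathcal K^j$ converges locally uniformly to an analytic function. For real $z$, Girsanov's theorem identifies the limit as $E\exp\{n\sup(\phi_z\star\mathcal L_\varepsilon-g)\}$. By (L5), this is the same for $\mathcal L$ and $\mathcal D$. The two limits therefore agree for complex $z$ as well.

Take $\operatorname{Re}z=(1,1)$. If $\delta|\zeta|^2\le\varepsilon^{-1/10}$, the two transforms $\hat\Theta$ differ negligibly. For the remaining $\zeta$, both are at most $e^{CL-\delta|\zeta|^2}$, because $g^\circ$ is infinite within $2\delta$ of the endpoints. Fourier inversion completes the proof. □

Let $\mathfrak A_2$ be the second line of the ensemble, and put $g^-(x)=\inf_{|y-x|\le20\delta}g(y)$.

**LEMMA 7.3.** *We have*
$$P\big(\mathfrak A^s\le g^-+2\eta\text{ everywhere, and }\mathfrak A_2>g^--6\eta\text{ somewhere}\big)\le CL\eta^4 .$$

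*Proof.* It suffices to prove the bound $C\eta^4$ on a unit interval $I$. By [D], we may replace the two lines by independent bridges $B_1,B_2$ on the concentric interval of length 3, and add the requirement $B_1>B_2$ to the event.

The processes $S=B_1+B_2$ and $U=B_1-B_2$ are independent. The event forces
$$\sup_I(S-2g^-)\in[-12\eta,4\eta].$$
This has probability at most $C\eta$, since $S$ contains an independent Gaussian component that is constant on $I$. At the point $x^*$ where the supremum is attained, which depends on $S$ only, we must have $U(x^*)\le16\eta$. By the reflection principle, a bridge stays positive and is this small at $x^*$ with probability at most $C\eta^3$, uniformly in its endpoints. □

*Proof of Proposition 7.1.* Outside a negligible event, $\mathfrak A^s$ oscillates by at most $\eta$ over distances $20\delta$ in $[-2L,2L]$. Then $\mathfrak A^s\le g^\circ$ implies $\mathfrak A^s\le g^-+2\eta$. By Lemma 7.3 and (L3), at a cost $C\varepsilon^{1.1}$ we may assume that the second line $f$ satisfies $f\le\min(g^--6\eta,L^3)$ on $[-2L,2L]$, and that $|\mathfrak A^s(\pm2L)|\le L^3$.

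Apply [D] with $k=1$. It remains to show that, for a Brownian bridge $B$ on $[-2L,2L]$ with these endpoint bounds, the two probabilities $P(f<B\le g^\circ)$ differ negligibly. Factors $e^{L^C}$ are harmless here.

Divide $[-2L,2L]$ into intervals $[x_{i-1},x_i]$ of length $\delta$, for $1\le i\le N$. Let $\chi_i$ be the indicator that, on the $i$-th interval, $B\le f$ somewhere and $B$ oscillates by at most $\eta$. We may replace $1_{\{B>f\}}$ by $\prod(1-\chi_i)$ with negligible error.

Call $(x,u)$ *low* if $u\le L^3+1$, and $u\le g(y)-5\eta$ whenever $|y-x|\le19\delta$. When $\chi_i=1$, the path is low on the $i$-th interval, so the condition $B\le g^\circ$ holds there automatically. The endpoints of the bridge are also low.

Let $H_i$ be the Brownian kernel on the $i$-th interval with weight $\chi_i$. Put $T_{ij}=T_{x_i,x_j}$. Let $R_{ij}$ be the kernel $T_{ij}$ with the additional weight $\prod_{i<l\le j}(1-\chi_l)$. Expand the product, and use the independence of $g^\circ$ across an interval of length $\delta$. This expresses $R_{0N}$ as a signed sum of products $THTH\cdots T$.

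Exchange the factors $T$ one at a time, and sum again. We get
$$R^{\mathcal L}_{0N}-R^{\mathcal D}_{0N}=\sum_{i<j}P_i\,\big(T_{ij}^{\mathcal L}-T_{ij}^{\mathcal D}\big)\,P_j' .$$
Here $P_0$ and $P'_N$ are the identity, $P_i=-R^{\mathcal L}_{0,i-1}H_i$, and $P_j'=-H_{j+1}R^{\mathcal D}_{j+1,N}$. These kernels are dominated by heat kernels. It therefore suffices to show that $T_{ij}^{\mathcal L}-T_{ij}^{\mathcal D}$ is uniformly negligible between low points.

A path that starts or ends at a low point can reach $g^\circ$ within distance $10\delta$ only by rising at least $4\eta$. The weight of such paths is negligible. If $j-i\le10$, both kernels are thus close to the heat kernel. Otherwise, we may replace $g$ by $+\infty$ outside $[x_{i+3},x_{j-3}]$, and apply Lemma 7.2. □

*Proof of Theorems 1.1 and 1.2.* Let $g$ be finite at finitely many points and $+\infty$ elsewhere. For dyadic $s<1$ put
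$$g_s(x)=\inf_y\{g(y)-\mathcal L_{s,1}(x,y)\},\qquad g_1=g .$$
Let $p(s)=P(\mathfrak A^s\le g_s)$, with $\mathfrak A^s$ independent of $\mathcal L$. By (L1) for $\mathcal L$ and for $\mathcal D$,
$$p(s)=P(\mathfrak A^s\star\mathcal L_\varepsilon\le g_{s+\varepsilon}),\qquad p(s+\varepsilon)=P(\mathfrak A^s\star\mathcal D_\varepsilon\le g_{s+\varepsilon}).$$

By (L3), outside probability $O(\varepsilon^2)$ we have $g_{s+\varepsilon}\ge-L$, and both evolved profiles lie below $-L$ outside $[-L,L]$. So we may replace $g_{s+\varepsilon}$ by a barrier. It is independent of the other objects, and Proposition 7.1 gives
$$|p(s)-p(s+\varepsilon)|\le C\varepsilon^{1.1}.$$
Sum over $s$ and let $\varepsilon\to0$. We obtain $p(s_0)=p(1)$. That is, $\mathfrak A^{s_0}\star\mathcal L_{s_0,1}$ has the law of $\mathfrak A^1$.

As $s_0\to0$, (L3) shows that both $\mathfrak A^{s_0}\star\mathcal L_{s_0,1}$ and $\mathcal L_{0,s_0}(0,\cdot)\star\mathcal L_{s_0,1}$ differ from $\mathcal L_{s_0,1}(0,\cdot)$ by $o(1)$ in probability. Hence $\mathcal L_1(0,\cdot)$ has the law of $\mathfrak A^1$.

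This holds for every limit point, which proves the convergence in Theorem 1.1. Moments converge by Lemma 2.2(c). Theorem 1.2 follows by time reversal, since Lemma 2.2 confines the maximizer to a compact set. □

## Appendix A. Proof of Lemma 3.1

Fix a level $c$ with unique shocks. Let $H_n^-$ be the best value of a path to the first terminal datum, raised by $c$, that passes through $\{D_n\le c\}$ at time $n$. Let $H_n^+$ be the best value of a path to the second datum through $\{D_n\ge c\}$.

An optimal continuation from either set stays in the corresponding sets at later times. Hence $H_n^\pm$ are nondecreasing in $n$. The function $Y_n=H-\min(H_n^-,H_n^+)$ is therefore nonincreasing, and
$$|X-c|\le Y_n\le\Delta_n(c).$$
In particular, $N(k)\le2kt$.

Put $l=C_0k^{10}$, with $C_0$ large. For $n>l$, consider the event
$$\mathcal K_n=\{Y_{n-l}\ge Y_n+1,\ \ Y_n\le k+l\}.$$
It occurs for at most $l(k+l+1)$ values of $n$, and only if $|X-c|\le k+l$. So $\int dc\sum_nP(\mathcal K_n)\le l^C$. We claim that
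$$P(\Delta_n\le k)\le l^CP(\mathcal K_n)+e^{-l^{c'}}P(\Delta_n\le k+2l)\tag{A.1}$$
for some $c'>0$. This gives
$$N(k)\le l^C+e^{-l^{c'}}N(k+2l).$$
The lemma follows by iteration, using $N(k)\le2kt$.

To prove (A.1), condition on the kicks outside $(n-l,n)$. They determine $\sigma_n$, and the remaining kicks change $\Delta_n$ by at most $2l$. So an event of conditional probability $O(e^{-l^{c}})$ may be absorbed in the last term of (A.1).

Let $\pi$ be the minimizer from the source to $(n,\sigma_n)$. If $\Delta_n\le k$, then by (3.1) the point $\pi_{n-l}$ lies in one of $Cl^{3/2}$ prescribed unit intervals. Fix one of them. We may assume two further properties.

First, $\pi$ stays within $l^{3/4}$ of the corresponding chord. This follows from Lemma 2.2(b) and ordering.

Second, $\pi$ collects marks above $1-\eta_0$ at no more than $l/4$ steps, where $\eta_0$ is a small constant. Indeed, since kinks are bounded, there are at most $l^CC^l$ possible sequences of unit cells visited by $\pi$. Each has this many such pins with probability at most $2^l(C\eta_0)^{l/4}$.

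By symmetry, we may also suppose that $\pi_i\le\sigma_i$ for at least half of the times $i\in(n-l,n)$.

We now add pins, for $i=n-1,n-2,\dots,n-l+1$ in turn. Use the intensity $l^{-0.9}\mu$, within distance $2l^{3/4}$ of the chord, and only in the set $\{\tilde D_i<c\}$. Tildes refer to the enlarged configuration. This set is determined by the kicks after time $i$.

Suppose that an optimal path from $(i,z)$ to the second datum used an added pin. From that pin it would be strictly better to go to the first datum, so $\tilde D_i(z)<c$. Consequently, on $\{\tilde D_i\ge c\}$ we have $\tilde\psi_i'=\psi_i'$ and $D_i\ge c$. It follows that
$$\{D_i<c\}\subset\{\tilde D_i<c\},\qquad\tilde H^+_{n-l}\le H .$$

On the other hand, there are at least $l/10$ pairwise nonadjacent times at which $\pi_i\le\sigma_i$ and $V_i(\pi_i)\le1-\eta_0$. At each of them, with probability at least $cl^{-0.9}$, a pin of mark above $1-\eta_0/2$ is added just to the left of $\pi_i$. Moving $\pi_i$ to it gains at least $\eta_0/4$.

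With probability at least $1/2$, the total gain exceeds $cl^{0.1}\ge k+1$. Then $\tilde H_n^\pm\ge H+1$. Since also $\tilde H\le H+l$, the enlarged configuration belongs to $\mathcal K_n$.

The likelihood ratio $\mathcal R$ of the enlarged configuration has the usual exponential form for a predictable change of intensity. The region has area at most $Cl^{7/4}$. Under the enlarged law, therefore,
$$\tilde E\,\mathcal R^r\le\exp(Cr^2l^{-1/20})\qquad\text{for }1\le r\le l^{0.9}.$$
So $\mathcal R\le2$ outside conditional probability $e^{-l^c}$. On the event $\mathcal R\le2$, the enlarged law is at most twice the original one. Summing over the unit intervals and the two sides gives (A.1). □

## Appendix B. Proof of Lemma 4.2

We first show that, for some $c_0>0$ and all large $t$,
$$P\big(\hat G(0,0;t,0)-vt\ge c_0t^{1/3}\big)\ge c_0 .\tag{B.1}$$
Suppose not. Then some scaling limit has $\hat{\mathcal L}_1\le0$ everywhere, by stationarity.

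By (2.3), Proposition 3.2 and Lemma 4.1(a), the increment of $\hat G$ over a distance $t^{2/3}$ has variance at least $ct^{2/3}$. So $\hat{\mathcal L}_1$ is not identically zero. Hence, for some $a>0$, a square of radius $a$ on the diagonal is *bad* with probability at least $a$. Bad means that $\hat{\mathcal L}_1\le-a$ throughout the square.

By (L3), $\mathcal L_N(0,0)\ge-CN^{1/3}$ with probability at least $1/2$. All steps of the optimal sequence have nonpositive values. So some block of $N^{1/4}$ consecutive unit steps has total value at least $-CN^{-5/12}$. During this block the path moves by $O(N^{-1/12})$, and it cannot make a step inside a bad square.

There is then a vertical column of $N^{1/4}$ squares, none of them bad, at one of $CN^2$ possible places. This has probability at most $CN^2(1-a)^{N^{1/4}}\to0$, a contradiction. This proves (B.1).

Divide a slab of duration $\varepsilon$ into about $B^{3/2}\varepsilon^{-1/2}$ equal pieces, with a sufficiently large constant factor, and apply (B.1) in each. Let $\mathcal P_\pm^0$ be the event that some path confined within $\delta/2$ of $\pm1$ has value at least $B$. By Lemma 2.2(b), for small $\varepsilon$ its probability $p_1$ satisfies
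$$p_1\ge\exp(-CB^{3/2}\varepsilon^{-1/2})\gg\exp(-c\delta^3\varepsilon^{-2}).$$
By Lemma 2.2(d), we can choose $C_1$ so that upper $C_1B$-regularity fails with probability at most $p_1^4$. Enlarging $C_1$ slightly, we may assume the same bound for the event that some path with endpoints in $Q_\pm$ has value above $C_1B$.

Let $M_\pm$ be the best value of a path with endpoints in $Q_\pm$ that stays within $2\delta$ of $\pm1$. For some $B'\in[B,C_1B]$, the events
$$\mathcal P_\pm^0\cap\{B'\le M_\pm\le B'+1\}$$
each have probability at least $p_1/(4C_1B)$. They are independent. Let $\mathcal P$ be their intersection. Then (i) holds.

For (ii), we discard three events:

1. the failure of upper regularity;
2. a deviation larger than $\delta/8$ from its chord by some minimizer with endpoints in $[-3,3]$;
3. a violation of the last bound in (ii) by a path that avoids the two strips of radius $\delta/2$.

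By Lemma 2.2 and ordering, the first two have probability $o(p_1^2)$ as $\varepsilon\to0$. The third has probability $o(1)$, and is independent of $\mathcal P^0_\pm$. So all three have conditional probability $o(1)$ given $\mathcal P$.

Outside these events, the bounds in (ii) hold. For $|x-y|\ge\delta/8$, they follow from regularity and the term $-(x-y)^2/2\varepsilon$. For $|x-y|<\delta/8$ and $(x,y)\in Q_\pm$, the value is at most $M_\pm$. In the remaining case, the minimizer avoids both strips.

The proof for one square is the same. □

## Appendix C. The directed landscape

Properties (L1)–(L3) of $\mathcal D$ are proved in [DOV, Section 10]. That paper also shows that Brownian last passage percolation converges to $\mathcal D$, together with its geodesics. The proof of Lemma 2.2(b) confines geodesics of $\mathcal D$ to strips. So (L4) follows as in Section 2, by resampling the Brownian increments outside strips before taking the limit.

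For (L5), consider one step of Brownian last passage,
$$h(y)=\sup_{x\le y}\{\phi(x)+B(y)-B(x)\}.$$
Let $\phi$ be an independent Brownian motion with $\phi(0)=0$, with drift $a$ on the left and $a'$ on the right, where $0<a'<a$. Then $h(0)$ is exponential with rate $a$.

By Burke's theorem [OY], the increments of $h$ on the left are Brownian with drift $a$, and are independent of $h(0)$. The weight $e^{(a-a')h(0)}$ has mean $a/a'$, and changes the rate of $h(0)$ to $a'$. This is the equilibrium for the drift on the right. By Burke's theorem again, the weighted increments on the right are Brownian with drift $a'$.

After $N$ steps we therefore have
$$E\big[e^{(a-a')h(0)}F(h-h(0))\big]=(a/a')^N\,EF(\phi).$$
As in (6.1), this identity can be centered at any point $y$. Take $a=1+z_1N^{-1/3}$ and $a'=1-z_2N^{-1/3}$. Center at $y=N$, and subtract $2N$ from $h$. The logarithm of the constant becomes
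$$N\log(a/a')+\tfrac N2(a^2-a'^2)-2N(a-a')\ \longrightarrow\ (z_1^3+z_2^3)/3 .$$
This is the constant in (L5) for $t=2$, the time that corresponds to $N$ steps. Other times follow by scaling.

Two observations justify the passage to the limit. First, $\phi_z$ is bounded by the maximum of $\phi_{(z_1+1,z_2)}$ and $\phi_{(z_1,z_2+1)}$. So the identity itself bounds $Ee^{(n+1)h(0)}$, which gives uniform integrability. Second, for $|x|>K$ we have $\phi_z\le\phi_{z/2}-cK$. So distant starting points do not contribute. □
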